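\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Periodic orbits of prescribed energy and of prescribed period for a semilinear wave equation on convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\bf Abstract} {\small We study the equation $u_{tt}-\Delta u+u^p=0$, with $p\geq3$ odd and Dirichlet conditions, on any smooth planar domain whose outer boundary has positive curvature. We prove that almost every energy level carries infinitely many smooth periodic orbits, and that for almost every $T$ there are smooth $T$-periodic solutions of arbitrarily large amplitude. No symmetry, genericity or spectral condition is imposed on the domain.}

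\tableofcontents

\section{Introduction and main results}

\noindent
Two theorems of Rabinowitz lie at the origin of Rabinowitz-Floer theory: a compact starshaped energy surface in $\mathbb R^{2n}$ carries a periodic orbit \cite{R1}, and a superlinear string has free vibrations of every period commensurable with its length \cite{R2}. Maalaoui and Martino \cite{MM} built a homology for starshaped potentials in Hilbert spaces and applied it to several equations, the string among them. Here we prove counterparts of both theorems for a membrane.

So, let $D\subset\mathbb R^2$ be a bounded domain with $C^\infty$ boundary, and consider
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
u_{tt}-\Delta u+u^p=0 & \text{in }\mathbb R\times D\\
u=0 & \text{on }\mathbb R\times\partial D
\end{array}\right.
\end{equation}
under the following hypotheses:
\begin{itemize}
\item[(A1)] $p\geq3$ is an odd integer;
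\item[(A2)] the outer boundary $\Gamma$ of $D$ has curvature $\kappa>0$ everywhere.
\end{itemize}
The energy
$$\mathcal E=\int_D\Big(\frac12u_t^2+\frac12|\nabla u|^2+\frac{u^{p+1}}{p+1}\Big)dx$$
is conserved, and for $E>0$ the level $S_E=\{\mathcal E=E\}$ is a bounded convex hypersurface in $H^1_0(D)\times L^2(D)$. We prove two theorems.

\begin{theorem}\label{thmE}
Assume (A1) and (A2). For almost every $E>0$, the surface $S_E$ carries infinitely many geometrically distinct periodic orbits of \eqref{eq}. They belong to $C^\infty(\mathbb R\times\overline D)$ and their minimal periods tend to zero.
\end{theorem}

\begin{theorem}\label{thmT}
Assume (A1) and (A2). For almost every $T>0$, problem \eqref{eq} has a sequence of $T$-periodic solutions $u_i\in C^\infty(\mathbb R\times\overline D)$ with $\|u_i\|_{L^\infty}\to\infty$.
\end{theorem}

\begin{remark}
On a general domain the eigenvalues of the periodic wave operator can be dense in $\mathbb R$, so the compactness required in \cite{MM} is not available. The small divisor method of Craig and Wayne \cite{CW} gives small periodic solutions on tori \cite{Bo,BB}, cubes \cite{GP}, Zoll manifolds \cite{BBP} and homogeneous spaces \cite{BP}, through separation properties of the spectrum and information on products of eigenfunctions. Neither is known for a general convex domain. To our knowledge, both theorems are the first of their kind for a class of planar domains without symmetry.
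\end{remark}

\noindent
Our solutions are waves of high frequency which travel along $\Gamma$. In Section 2 we construct them approximately. In Section 3 we show that an accurate family of approximate solutions can be corrected for most values of its parameter, provided that a transversality condition holds. This condition is verified in Section 4. After some remarks, the two theorems are deduced in Section 6.

\section{Approximate solutions}

\noindent
By the scaling $u\mapsto R^{2/(p-1)}u(Rt,Rx)$ we may assume that $\Gamma$ has length $2\pi$. We look for solutions $u(\Omega t,x)$ with
$$u(\phi,x)=\sum_{k\ \mathrm{odd}}u_k(x)e^{ik\phi},\qquad F(\Omega,u):=\Omega^2u_{\phi\phi}-\Delta u+u^p=0 .$$
We denote by $X_K$ the space of such series with $|k|\le K$, and by $\Pi_K$ the projection on it. We put
$$\langle u,v\rangle=\frac1{2\pi}\int_0^{2\pi}\!\!\int_Duv,\qquad |u|_0=\sum_k\|u_k\|_{L^2},\qquad |u|_2=\sum_k\|u_k\|_{H^2},$$
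and $\|\cdot\|$ stands for the $L^2$ norm or the $L^2$ operator norm. The coefficients of an unknown are always in $H^2\cap H^1_0$. Note that $|uv|_2\le C|u|_2|v|_2$. We fix once and for all
$$Q=1000,\qquad S=100Q,\qquad N=9pS+5 .$$

Near $\Gamma$ we use the arclength $s$ and the distance $y$ from $\Gamma$, so that
$$dx=g\,ds\,dy,\qquad \Delta=g^{-1}\partial_y\,g\,\partial_y+(g^{-1}\partial_s)^2,\qquad g=1-\kappa(s)y .$$
We fix a cut-off $0\le\chi(y)\le1$ supported in this collar and equal to $1$ near $y=0$.

\subsection{The choice of the profile}

\noindent
Let $-\alpha_1>-\alpha_2>\dots$ be the zeros of the Airy function. The Dirichlet operator $H(s)=-\partial_Y^2+2\kappa(s)Y$ on $Y>0$ has simple eigenvalues and normalized eigenfunctions
$$\nu_n(s)=\alpha_n(2\kappa)^{2/3},\qquad \beta_n(s,Y)=b_n(s)\Ai\big((2\kappa)^{1/3}Y-\alpha_n\big),\quad b_n>0 .$$
We write $[e]$ for the mean of a periodic function $e(s)$, and $c_n=[\nu_n]/2$. Given $n_0$, we set $\beta=\beta_{n_0}$, $\nu=\nu_{n_0}$ and
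$$\gamma=\frac1{2\pi^2}\iiint\beta^{p+1}\cos^{p+1}\theta\;d\theta\,ds\,dY>0 .$$

\begin{lemma}\label{airy}
There are integers $n_0$ and $m_0\geq1+pN$ such that
\begin{itemize}
\item[(i)] $\alpha_n\neq m^{2/3}\alpha_{n_0}$ for all $n\geq1$ and $2\le m\le m_0$;
\item[(ii)] $\gamma(m_0^2-1)\geq p\|\beta\|_\infty^{p-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $n_0$ large and $m_0=\lfloor\sqrt{n_0}\rfloor$. By \cite[\S9.9]{DLMF},
$$\alpha_n^{3/2}=t_n+\frac5{32t_n}+O(n^{-3}),\qquad t_n=\frac{3\pi}8(4n-1).$$
If (i) fails, then $n>n_0$ and
$$t_n-mt_{n_0}=\frac5{32}\Big(\frac m{t_{n_0}}-\frac1{t_n}\Big)+O(mn_0^{-3}).$$
The right side is positive and $O(n_0^{-1/2})$, while the left side belongs to $\frac{3\pi}8\mathbb Z$. This is impossible. Next, $\Ai$ is bounded and decays at $+\infty$, so $b_{n_0}^{-2}\le C\alpha_{n_0}$. The ratio $\max b_{n_0}/\min b_{n_0}$ depends only on $\kappa$. Since $\|\beta\|_\infty\le C\max b_{n_0}$ and $\gamma\geq c\min b_{n_0}^{p+1}$, we get $\|\beta\|_\infty^{p-1}/\gamma\le C\alpha_{n_0}\le Cn_0^{2/3}$, and (ii) follows.
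\end{proof}

\noindent
From now on $n_0$ and $m_0$ are fixed.

\subsection{Construction of the waves}

\noindent
Let $j$ be a large integer, and put
$$\varepsilon=j^{-1/3},\qquad \delta=\varepsilon^{r-4},\qquad Y=\frac y{\varepsilon^2},\qquad\Theta_0(s)=js-\frac1{2\varepsilon}\int_0^s(\nu-[\nu]).$$
We will take $r=2p+2$ for Theorem \ref{thmE} and $r=2$ for Theorem \ref{thmT}. Let $I\subset(0,\infty)$ be a compact interval, and let $\mathcal O$ be a bounded complex neighbourhood of $I$ with closure in $\{\operatorname{Re}a>0\}$.

\begin{proposition}\label{wkb}
For large $j$ there are $\Omega=\Omega_j(a)$ and $u_0=u_0(a)\in X_{m_0}$, holomorphic in $a\in\mathcal O$ and real for real $a$, such that, uniformly in $\mathcal O$,
\begin{gather}
|F(\Omega,u_0)|_0\le C\varepsilon^{N-4},\qquad |u_0|_2\le Cj^2,\label{res}\\
u_0=(a\delta)^{\frac1{p-1}}\chi\Big(\beta\cos(\phi-\Theta_0)+O\big(\varepsilon(1+Y)^{-2}\big)\Big),\label{shape}\\
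\Omega^2=\lambda+\delta\big(\gamma a+O(\varepsilon)\big),\qquad \sqrt\lambda=j+c_{n_0}j^{1/3}+O(\varepsilon).\label{freq}
\end{gather}
Here $\lambda$ does not depend on $a$ or $I$. Moreover there is $\psi\in H^2\cap H_0^1(D;\mathbb C)$, independent of $a$, with $\|\psi\|=1$ and
\begin{equation}\label{psi}
\|(\Delta+\lambda)\psi\|=o(\delta),\qquad \psi=(2\pi)^{-1/2}\varepsilon^{-1}\chi\beta e^{-i\Theta_0}+O_{L^2}(\varepsilon).
\end{equation}
\end{proposition}

\begin{proof}
Given a periodic function $e(s)$ and a profile $U(\theta,s,Y)$ vanishing at $Y=0$, set
$$\Omega^2=\varepsilon^{-6}(1+\varepsilon^2[e]),\qquad \Theta=js-\frac1{2\varepsilon}\int_0^s(e-[e]),\qquad u=(a\delta)^{\frac1{p-1}}U(\phi-\Theta,s,Y).$$
Then $F(\Omega,u)=(a\delta)^{1/(p-1)}\varepsilon^{-4}\mathcal N$, where
$$\mathcal N=\varepsilon^{-2}\big((1+\varepsilon^2[e])\partial_\theta^2-(g^{-1}\mathcal D)^2\big)U-g^{-1}\partial_Y(gU_Y)+a\varepsilon^rU^p$$
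and $\mathcal D=\varepsilon^3\partial_s-\big(1-\frac{\varepsilon^2}2(e-[e])\big)\partial_\theta$. Expanding with $g=1-\varepsilon^2\kappa Y$, we find
$$\mathcal N=-U_{YY}+(e-2\kappa Y)U_{\theta\theta}+2\varepsilon U_{s\theta}+a\varepsilon^rU^p+\varepsilon^2\mathcal BU .$$
Here $\mathcal B$ is a power series in $\varepsilon$ of linear differential operators, whose coefficients are independent of $\theta$ and polynomial in $Y,e,e',[e]$. Integration by parts gives the identity of formal series
\begin{equation}\label{noether}
\iiint\mathcal N\,U_\theta\,g\;d\theta\,ds\,dY=0 .
\end{equation}

We solve $\mathcal N=O(\varepsilon^N)$ with $U$ and $e$ polynomial in $(\varepsilon,a)$. The coefficient of $\varepsilon^i$ in $U$ will be real, smooth in $s$ and Schwartz in $Y$, with only odd harmonics $|m|\le1+pi$ in $\theta$. As $r\geq2$, the coefficients of $\mathcal N$ then have the same properties. The operator $\mathcal A=-\partial_Y^2+(\nu-2\kappa Y)\partial_\theta^2$ has, on the harmonic $m>0$, the eigenvalues $(2\kappa)^{2/3}m^{4/3}(\alpha_n-m^{2/3}\alpha_{n_0})$. By Lemma \ref{airy}(i), the equation $\mathcal AW=R$ is solvable in our class as soon as $R$ is orthogonal, for every $s$, to $\beta\cos\theta$ and $\beta\sin\theta$.

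We start with $e=\nu$ and $U=\beta\cos\theta+\varepsilon U_1$, where $\mathcal AU_1=2\beta_s\sin\theta$. This is solvable because $\int\beta\beta_s\,dY=0$, and it gives $\mathcal N=O(\varepsilon^2)$. Suppose that $\mathcal N=\varepsilon^iR+O(\varepsilon^{i+1})$ with $2\le i<N$. Adding $\varepsilon^{i-1}\rho(s)\beta\cos\theta+\varepsilon^iW$ to $U$ and $\varepsilon^ie_i(s)$ to $e$ replaces $R$ by
$$R+\mathcal AW-e_i\beta\cos\theta-2(\rho\beta)_s\sin\theta .$$
We choose
$$e_i=\frac1\pi\iint R\beta\cos\theta\,d\theta\,dY,\qquad 2\rho'=\frac1\pi\iint R\beta\sin\theta\,d\theta\,dY,\qquad[\rho]=0 .$$
By \eqref{noether}, the second integral has zero mean in $s$, so $\rho$ is periodic. Now $W$ can be chosen to cancel the term of order $i$.

Let $u_0=\chi u$. The cut-off produces an error $O(\varepsilon^\infty)$, and the Taylor remainders of $g^{-1}$ are absorbed by the decay in $Y$. Since $e=\nu+O(\varepsilon^2)$, we have $\Theta=\Theta_0+O(\varepsilon)$, also for complex $a$. As $\delta^{1/(p-1)}\le\varepsilon^{-1}$ and $dy=\varepsilon^2dY$, we obtain \eqref{res} and \eqref{shape}.

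The parameter $a$ first appears at the step $i=r$, through the term $a\beta^p\cos^p\theta$, which adds $\gamma a$ to $[e_r]$. This proves \eqref{freq}, with $\lambda$ the value of $\Omega^2$ at $a=0$. Finally, for $a=0$ the construction is linear and $\chi U(\phi-\Theta,s,Y)=\operatorname{Re}(e^{i\phi}\Psi)$. The function $\psi=\Psi/\|\Psi\|$ satisfies $\|(\Delta+\lambda)\psi\|\le C\varepsilon^{N-4}$, and \eqref{psi} follows.
\end{proof}

\noindent
By the Cauchy estimates, \eqref{shape} and \eqref{freq} can be differentiated with respect to $a\in I$.

\section{Stability}

\noindent
In this section we do not use (A2). About the Dirichlet eigenvalues $\lambda_i$ of $D$ we need only the bound
\begin{equation}\label{weyl}
\#\{i:\lambda_i\le\Lambda\}\le C\Lambda .
\end{equation}
The constants $C$ depend only on $D,p,I,\mathcal O$. We are given a number $P_0$, a real $\xi\in X_1$ with $\|\xi\|\le P_0$, and holomorphic maps $\Omega(a)$ and $u_0(a)\in X_{P_0}$ on $\mathcal O$, real for real $a$. We put
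$$L(u)z=\Omega^2z_{\phi\phi}-\Delta z+pu^{p-1}z+\langle z,\xi\rangle\xi$$
and we assume:
\begin{itemize}
\item[(H1)] $|\Omega|\le P_0$, $|u_0|_2\le P_0^{1/p}$ and $|F(\Omega,u_0)|_0\le P_0^{-S}$ on $\mathcal O$;
\item[(H2)] $\Omega\geq1$, $\partial_a\Omega\geq1/P_0$ and $|\langle\partial_\phi u_0,\xi\rangle|\geq1/P_0$ on $I$;
\item[(H3)] if $a\in I$, $K\geq P_0$ and $z\in X_K$ is real with $\|z\|=1$ and $\|\Pi_KL(u_0)z\|\le1/P_0$, then
$$\big\langle\partial_a(L(u_0))z,z\big\rangle\le-1/P_0 .$$
\end{itemize}

\begin{theorem}\label{stab}
There is $C$ such that, if $P_0\geq C$ and (H1)--(H3) hold, then there are a compact set $G\subset I$ with $|I\setminus G|\le C/P_0$ and real functions $w(a)$, $a\in G$, for which $u_0+w$ is smooth and $F(\Omega,u_0+w)=0$. In the norm $|\cdot|_2$, the maps $w$ and $\partial_\phi w$ have supremum and Lipschitz constant on $G$ at most $P_0^{-10}$.
\end{theorem}

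\noindent
We will first solve $\widetilde F(u):=F(\Omega,u)+\langle u-u_0,\xi\rangle\xi=0$, whose linearization is $L(u)$. Let
$$P_n=P_0^{Q^n},\qquad r_n=P_n^{-20},\qquad \eta_n=P_n^{-2^nS}.$$
At stage $n$ we will have a finite family $\mathcal J_n$ of closed intervals of length $2r_n$, at mutual distance at least $P_n^{-21}$, each contained in an interval of $\mathcal J_{n-1}$. For $J\in\mathcal J_n$, on the complex disc of radius $4r_n$ concentric with $J$, we will have a holomorphic map $u_n\in X_{P_n}$, real for real $a$, with
\begin{equation}\label{ind}
|\widetilde F(u_n)|_0\le\eta_n,\qquad |u_n-u_{n-1}|_2\le\eta_{n-1}^{1/2}=P_n^{-25\cdot2^n}\quad(n\geq1).
\end{equation}
For $n=0$ we pack $I$ with such intervals, losing a measure at most $C/P_0$. By the Cauchy estimates, on the disc of radius $2r_n$,
\begin{equation}\label{close}
|u_n-u_0|_2+|\partial_a(u_n-u_0)|_2\le P_0^{-10}.
\end{equation}

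\subsection{Inversion of the linearized operator}

\noindent
The point of the next lemma is to truncate at the end of a long run of time frequencies across which solutions of the linearized equation decay. The position of the run depends on the parameter, and it is found by averaging.

\begin{lemma}\label{inv}
Let $J\in\mathcal J_n$, $P=P_n$ and $P^{Q-1}\le M\le P^Q/2$. For all $a_*\in J$ outside a set of measure $C|J|/P$, there are linear maps $\mathcal R_M(a):X_{M/2}\to X_{2M}$, holomorphic for $|a-a_*|<5r_{n+1}$ and real for real $a$, such that
$$|\mathcal R_Mf|_2\le M^8|f|_0,\qquad |L(u_n)\mathcal R_Mf-f|_0\le e^{-\sqrt P}|f|_0 .$$
\end{lemma}

\begin{proof}
Let $L_K$ be the operator $\Pi_KL(u_n)$ on $X_K$, and write $pu_n^{p-1}=\sum_{|m|\le pP}V_me^{im\phi}$. Since $H^2\subset C^{1/2}(\overline D)$,
\begin{equation}\label{V}
\sum_m\big(\|V_m\|_{C^{1/2}}+\|\partial_aV_m\|_{C^{1/2}}\big)\le CP .
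\end{equation}
We choose $a\in J$ and an integer $K\in[M,2M]$ independently and uniformly, and we put $\mathcal K=\{k\text{ odd}:K-P^2\le k\le K\}$. Each of the conditions \eqref{c1}, \eqref{c2}, \eqref{c3} below will fail with probability at most $C/P$.

\medskip\noindent
\emph{Step 1.} The first condition is
\begin{equation}\label{c1}
\|L_K^{-1}\|\le M^5 .
\end{equation}
For fixed $K$, the $L_K$ form an analytic family of real self-adjoint operators with compact resolvent. The ordered eigenvalues are Lipschitz in $a$, and almost everywhere their derivatives have the form $\langle\partial_aL_Kz,z\rangle$ with $z$ a real unit eigenvector. By (H3) and \eqref{close}, this derivative is at most $-1/(2P_0)$ whenever the eigenvalue has modulus at most $1/(2P_0)$. So each eigenvalue lies in $[-M^{-5},M^{-5}]$ only on an interval of length at most $4PM^{-5}$. Since $L_K\geq-\Delta-CP^2M^2$, at most $CP^2M^3$ eigenvalues are concerned, by \eqref{weyl}. The probability of failure is at most $CP^{23}M^{-2}$.

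\medskip\noindent
\emph{Step 2.} Let $T_k=-\Delta+V_0-\Omega^2k^2$ and $B=P^{26}$. The second condition is
\begin{equation}\label{c2}
\|T_k^{-1}\|\le B\qquad\text{for all }k\in\mathcal K .
\end{equation}
The eigenvalues of $-\Delta+V_0$ are $CP$-Lipschitz in $a$, while $\partial_a(\Omega^2k^2)\geq M^2/(2P)$. For given $k$, at most $CP^2M^2$ of them are concerned, and each excludes a measure at most $CP/(BM^2)$. As $|J|=2P^{-20}$ and $\#\mathcal K\le P^2$, the probability of failure is at most $CP^{25}/B$.

\medskip\noindent
\emph{Step 3.} Let $W=P^{60}$, and let $E_k$ be the spectral projection of $-\Delta$ on $[\Omega^2k^2-W,\Omega^2k^2+W]$. Cut $D$ into at most $CP^{240}$ pieces $q$ by a square grid of side $P^{-120}$. The third condition, on Hilbert-Schmidt norms, is
\begin{equation}\label{c3}
\sum_q\|E_k\mathbf 1_qE_{k'}\|_{HS}^2\le M^{-1/2}\qquad\text{for all }k\neq k'\text{ in }\mathcal K .
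\end{equation}
Fix the offsets $K-k$ and $K-k'$, so that $m=k'-k\neq0$ is fixed. If $\varphi_i$ are real orthonormal eigenfunctions, the numbers $\pi_{il}=\sum_q(\int_q\varphi_i\varphi_l)^2$ satisfy $\sum_l\pi_{il}=1$. The left side of \eqref{c3} is the sum of $\pi_{il}$ over the pairs with
\begin{equation}\label{pair}
|\lambda_i-\Omega^2k^2|\le W,\qquad|\lambda_l-\Omega^2(k+m)^2|\le W .
\end{equation}
Fix $(i,l)$. Since $\Omega\geq1$, \eqref{pair} implies
$$\sqrt{\lambda_l/\lambda_i}=1+\frac mk+O(WM^{-2}),$$
a relation in which $a$ does not appear. It leaves at most $CW$ values of $k$. For each of them, the first inequality in \eqref{pair} confines $a$ to a set of measure $CPW/M^2$. Hence \eqref{pair} has probability at most $CP^{21}W^2M^{-3}$. Only $CP^2M^2$ indices $i$ occur, so the expectation of the left side of \eqref{c3} is at most $CP^{23}W^2/M$. By Markov's inequality and a sum over at most $CP^4$ pairs of offsets, the probability of failure is at most $CP^{147}M^{-1/2}$.

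\medskip\noindent
\emph{Step 4.} Thus, for $a_*$ outside a set of measure $C|J|/P$, some $K$ satisfies the three conditions. Let $k\neq k'$ be in $\mathcal K$. We approximate $V_m$ by a constant on each $q$, and use \eqref{c3} with the Cauchy-Schwarz inequality:
$$\|E_kV_mE_{k'}\|\le C\|V_m\|_{C^{1/2}}\big(P^{-60}+P^{120}M^{-1/4}\big)\le C\|V_m\|_{C^{1/2}}P^{-60}.$$
Also, $\|(1-E_k)T_k^{-1}\|\le W^{-1}\|(T_k-V_0)T_k^{-1}\|\le CBP^{-59}$, and the same holds for the adjoint. Therefore $\|T_k^{-1}V_mT_{k'}^{-1}\|\le C\|V_m\|_{C^{1/2}}P^{-7}$, and by \eqref{V}
\begin{equation}\label{two}
\sum_{k'\in\mathcal K\setminus\{k\}}\|T_k^{-1}V_{\pm(k-k')}T_{k'}^{-1}\|\cdot\sum_m\|V_m\|_\infty\le\frac14 .
\end{equation}
For complex $a$ with $|a-a_*|<5r_{n+1}$, the operators $L_K$, $T_k$ and $V_m$ change by at most $M^{-17}$. So \eqref{c1}, \eqref{c2} and \eqref{two} remain true with the bounds doubled.

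Define $\mathcal R_M=L_K^{-1}$, and let $z=\mathcal R_Mf$ with $f\in X_{M/2}$. Elliptic regularity gives
$$|z|_2\le CM^{1/2}(\|f\|+P^2M^2\|z\|)\le M^8|f|_0 .$$
For $k\in\mathcal K$ we have $z_k=-T_k^{-1}\sum_{m\neq0}V_mz_{k-m}$, and $z_k=0$ for $k>K$. We substitute this relation into itself. By \eqref{two}, the function $\zeta(t)=\max_{k\geq t}\|z_k\|$ satisfies
$$\zeta(t)\le\tfrac12\,\zeta(t-2pP)\qquad\text{for }t\geq K-P^2+pP .$$
Hence $\|z_k\|\le2^{-P/(3p)}|z|_0$ for $k\geq K-pP$. The same holds for $k\le-K+pP$, since $T_{-k}=T_k$. Only these coefficients enter $L(u_n)z-f=(1-\Pi_K)(pu_n^{p-1}z)$, and the lemma follows.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{stab}]
Suppose that stage $n$ is complete. Let $P=P_n$ and $M_i=(4p)^iP^{Q-1}$ for $1\le i\le4Q$. Pack each $J\in\mathcal J_n$ with intervals of length $2r_{n+1}$ separated by gaps $P_{n+1}^{-21}$. Let $\mathcal J_{n+1}$ consist of those which contain a point $a_*$ where Lemma \ref{inv} applies for all the $M_i$. We lose a proportion at most $C/P$ of $J$. On the new discs, define
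$$v_0=u_n,\qquad v_i=v_{i-1}-\mathcal R_{M_i}\widetilde F(v_{i-1}),\qquad u_{n+1}=v_{4Q}.$$
This makes sense because $v_i\in X_{2M_i}$ implies $\widetilde F(v_i)\in X_{M_{i+1}/2}$. Also, $u_{n+1}\in X_{P_{n+1}}$. By Lemma \ref{inv} and Taylor's formula,
$$|\widetilde F(v_i)|_0\le\Big(e^{-\sqrt P}+CP^{8Q+1}\big(|v_{i-1}-u_n|_2+|v_i-u_n|_2\big)\Big)|\widetilde F(v_{i-1})|_0 .$$
We have $e^{-S\log^2P}\le\eta_n\le P^{-100Q}$. So induction on $i$ gives
$$|v_i-u_n|_2\le2P^{8Q}\eta_n,\qquad|\widetilde F(v_i)|_0\le\eta_n^{1+i/2}.$$
Since $\eta_{n+1}=\eta_n^{2Q}$, this is \eqref{ind} at stage $n+1$.

Let $G=\bigcap_n\bigcup\mathcal J_n$, so that $|I\setminus G|\le C/P_0$. By \eqref{ind}, the $u_n$ converge on $G$ in $|\cdot|_2$, with all their $\phi$-derivatives, to a zero $u=u_0+w$ of $\widetilde F$. The Lipschitz constant of $u_n-u_{n-1}$ on $G$ is at most $CP_n^{21-50}$: we use the Cauchy estimate for two points in the same interval of $\mathcal J_n$, and the gaps otherwise. A derivative in $\phi$ costs a factor $P_n$. This proves the bounds on $w$.

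Since $\langle F(\Omega,u),u_\phi\rangle=0$, we have $\langle w,\xi\rangle\langle\xi,u_\phi\rangle=0$. The second factor is not zero, by (H2) and the bound on $w_\phi$. Hence $F(\Omega,u)=0$. Smoothness in $x$ follows by elliptic bootstrap from $\Delta u=\Omega^2u_{\phi\phi}+u^p$.
\end{proof}

\section{Transversality}

\noindent
We return to the waves of Section 2. When $a$ grows, the growth of $\Omega$ lowers the eigenvalues of $L(u_0)$, and the growth of the potential raises them. The potential is concentrated in a layer of width $j^{-2/3}$ along $\Gamma$. We will obtain (H3) by showing that, for suitable $j$, the low harmonics of an approximate null vector have no mass in this layer.

\subsection{Non-concentration at the boundary}

\noindent
Let $\sigma_n(\mu)=\mu-c_n\mu^{1/3}$. In the next lemma, limits are taken along a sequence $\mu\to\infty$.

\begin{lemma}\label{layer}
Let $z=z_\mu\in H^2\cap H^1_0(D;\mathbb C)$ satisfy $\|z\|=O(1)$ and $\|(\Delta+\mu^2)z\|=o(\mu)$. Assume one of the following:
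\begin{itemize}
\item[(a)] $\liminf\dist(\sigma_n(\mu),\mathbb Z)>0$ for every $n$;
\item[(b)] the same holds for every $n\neq n_0$, we have $\mu=j+c_{n_0}j^{1/3}+o(1)$, and $\int z\psi=\int z\overline\psi=0$.
\end{itemize}
Then $\int_{\{y\le R\mu^{-2/3}\}}|z|^2dx\to0$ for every $R>0$.
\end{lemma}

\begin{proof}
In this proof $h=\mu^{-1/3}$, $Y=y/h^2$ and $v(s,Y)=hz=\sum_lv_l(Y)e^{ils}$.

\medskip\noindent
\emph{Step 1: a priori bounds.} We have $\|z\|_{H^1}\le C\mu$ and $\|z\|_{H^2}\le C\mu^2$. The Rellich identity gives
$$\|\partial_yz\|_{L^2(\Gamma)}^2\le C\big(\|\nabla z\|^2+\mu^2\|z\|^2+\|(\Delta+\mu^2)z\|\,\|\nabla z\|\big)\le C\mu^2,$$
that is, $\sum_l|v_l'(0)|^2\le C$. Now $\Delta-\partial_y^2-\partial_s^2$ is the sum of $O(y)\partial_s^2$ and first order terms. Hence
$$v_l''+\tau_lv_l=q_l,\qquad\tau_l=h^4(\mu^2-l^2),\qquad\sum_l\int_0^{2R}|q_l|^2dY\le C_R .$$
For every $l$,
$$\int_0^R\big(|v_l'|^2+|\tau_l||v_l|^2\big)\le C_R\Big(|v_l'(0)|^2+\int_0^{2R}\big(|q_l|^2+|v_l|^2\big)\Big).$$
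Indeed, for $\tau_l\geq0$ we differentiate $|v_l'|^2+\tau_l|v_l|^2$ and use $v_l(0)=0$. For $\tau_l<0$ we multiply the equation by $\overline{v_l}$ times the square of a cut-off. Summing over $l$, and using $|\tau_l|\geq h\,\big||l|-\mu\big|$, we get for every $R$
\begin{equation}\label{tight}
\sum_l\int_0^R\Big(|v_l'|^2+h\,\big||l|-\mu\big|\,|v_l|^2\Big)dY\le C_R .
\end{equation}

\noindent
\emph{Step 2: reduction.} Let $\rho(Y)\geq0$ be a compactly supported cut-off equal to $1$ on $[0,R]$. We must show that $\iint v\,(\rho\overline v)\,g\,ds\,dY\to0$. Expand $\rho\overline v=\sum_nf_n(s)\beta_n(s,Y)$. By \eqref{tight}, the quantity $\sum_n\int\nu_n|f_n|^2ds$ is bounded, so the terms with large $n$ have uniformly small sum in $L^2$. Again by \eqref{tight}, the part of $\rho\overline v$ with frequencies $\big||l|-\mu\big|>\Lambda/h$ has norm $O(\Lambda^{-1/2})$. As $\beta_n$ is a fixed smooth function, the same is true for each $f_n$, up to $o(1)$. The hypotheses are invariant under $z\mapsto\overline z$. So it is enough to prove that
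\begin{equation}\label{test}
\int_Dz\;h^{-1}\chi f\beta_n\,dx\to0
\end{equation}
when $n$ and $\Lambda$ are fixed and $f=f_\mu(s)$ is bounded in $L^2$, with frequencies $|l-\mu|\le\Lambda/h$.

\medskip\noindent
\emph{Step 3: a test function.} Let $\partial=-i\partial_s-\mu$. The self-adjoint operator $\mathcal T=\partial+\nu_n/(2h)$ on the circle has the eigenvalues $l-\sigma_n(\mu)$, $l\in\mathbb Z$, with eigenfunctions
$$\exp i\Big(ls-\frac1{2h}\int_0^s(\nu_n-[\nu_n])\Big).$$
The eigenvalues stay away from zero, except in case (b) for $n=n_0$ and $l=j$. The exceptional eigenfunction is $e^{i\Theta_0}+o(1)$, because $h^{-1}-\varepsilon^{-1}\to0$. For it, \eqref{test} follows from \eqref{psi} and $\int z\overline\psi=0$, so we may remove this component from $f$. In all cases we can then solve $\mathcal Tc=f$ with $c$ bounded in $L^2$. Since $h\partial f$ is bounded and $h\partial c=hf-\nu_nc/2$, the functions $h\partial c$ and $(h\partial)^2c$ are bounded in $L^2$ as well.

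On the product of $c$ with a fixed function which is smooth in $s$ and Schwartz in $Y$, we therefore have
$$h^4(\Delta+\mu^2)=-(H(s)+2h\partial)+O(h^2)\qquad\text{in }L^2(ds\,dY).$$
Let $\widetilde\beta$ solve $(H-\nu_n)\widetilde\beta=2i\partial_s\beta_n$ with $\widetilde\beta|_{Y=0}=0$. This is possible since $\partial_s\beta_n\perp\beta_n$. Then
$$(H+2h\partial)\big(c(\beta_n+h\widetilde\beta)\big)=2h(\mathcal Tc)(\beta_n+h\widetilde\beta)+O(h^2)=2hf\beta_n+O(h^2).$$
So the function $\Phi=h^{-1}\chi c(\beta_n+h\widetilde\beta)\in H^2\cap H_0^1$ is bounded in $L^2(D)$, and
$$\mu^{-1}(\Delta+\mu^2)\Phi=-2h^{-1}\chi f\beta_n+O_{L^2(D)}(h).$$
As $\int z(\Delta+\mu^2)\Phi=\int\Phi(\Delta+\mu^2)z=o(\mu)$, we obtain \eqref{test}.
\end{proof}

\subsection{Admissible sequences}

\noindent
For odd $m\in[1,m_0]$ and $n\geq1$ with $(m,n)\neq(1,n_0)$, let $d_{mn}=mc_{n_0}-m^{1/3}c_n$. None of these numbers is zero, by Lemma \ref{airy}(i).

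\begin{definition}
A sequence of integers $j\to\infty$ is admissible if
$$\liminf\dist(d_{mn}j^{1/3},\mathbb Z)>0$$
for each such pair $(m,n)$.
\end{definition}

\noindent
We let $\xi_1,\xi_2$ be the real and imaginary parts of $\sqrt2e^{i\phi}\psi$, and $\xi_3,\xi_4$ those of $\sqrt2e^{i\phi}\overline\psi$.

\begin{proposition}\label{trans}
Let $r\in\{2,2p+2\}$. For all large $j$ in an admissible sequence, the family of Proposition \ref{wkb} satisfies (H1)--(H3) with $P_0=j^{3p}$ and $\xi=\sqrt\delta\,\xi_2$.
\end{proposition}

\begin{proof}
Note that $1/P_0=o(\delta)$ and $\delta=o(j)$. Condition (H1) follows from \eqref{res}, \eqref{freq} and the choice of $N$. Condition (H2) holds because $\partial_a\Omega\geq c\delta/j$ and $|\langle\partial_\phi u_0,\xi\rangle|\geq c\,\delta^{\frac12+\frac1{p-1}}\varepsilon\geq c\,\varepsilon^{p+2}$.

For (H3), write $L=L(u_0)$. Along any subsequence of the $j$, take $a\in I$, $K\geq P_0$ and a real $z\in X_K$ with $\|z\|=1$ and $\|\Pi_KLz\|=o(\delta)$. It suffices to prove that
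\begin{equation}\label{goal}
\langle\partial_aLz,z\rangle\le-\gamma\delta+o(\delta).
\end{equation}
Put $v=p\big(\chi\beta\cos(\phi-\Theta_0)\big)^{p-1}\geq0$. By \eqref{shape}, uniformly in $(\phi,x)$,
$$pu_0^{p-1}=a\delta v+o(\delta),\qquad\partial_a(pu_0^{p-1})=\delta v+o(\delta).$$
For each integer $l\neq0$, the integral of $e^{il\Theta_0}$ against a fixed smooth function of $s$ tends to zero. So in the integrals below, $\phi-\Theta_0$ and $\phi+\Theta_0$ may be averaged independently, up to $o(1)$. In particular the $\xi_i$ are orthonormal up to $o(1)$. Write
$$z=\sum_{i=1}^4x_i\xi_i+z'+z'',$$
where $z''=(1-\Pi_{m_0})z$ and $z'\in X_{m_0}$ is orthogonal to the $\xi_i$.

For odd $m\in[1,m_0]$, the equation for $z$ and \eqref{psi} give $\|(\Delta+m^2\Omega^2)z_m'\|=O(\delta)=o(j)$. By \eqref{freq},
$$\sigma_n(m\Omega)=mj+d_{mn}j^{1/3}+o(1)\qquad\text{for }(m,n)\neq(1,n_0).$$
So Lemma \ref{layer} applies with $\mu=m\Omega$, in case (b) if $m=1$ and in case (a) otherwise. As $\beta$ decays in $Y$, we get
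\begin{equation}\label{zp}
\|\sqrt v\,z'\|\to0 .
\end{equation}

Next we show that $x_i\to0$. By \eqref{freq} and \eqref{psi},
$$\delta^{-1}L\xi_i=a(v-\gamma)\xi_i+\langle\xi_i,\xi_2\rangle\xi_2+o_{L^2}(1).$$
Since $v\xi_i\in X_p\subset X_{m_0}$, this and \eqref{zp} give $\langle L\xi_i,z'+z''\rangle=o(\delta)$. Over a period we have
$$p\int\cos^{p-1}\sin^2=\int\cos^{p+1},\qquad p\int\cos^{p-1}=(p+1)\int\cos^{p+1}.$$
So the matrix $\langle v\xi_i,\xi_l\rangle$ tends to $\gamma\operatorname{diag}\big(p,1,\frac{p+1}2,\frac{p+1}2\big)$, and
$$\delta^{-1}\langle L\xi_i,\xi_l\rangle=\operatorname{diag}\Big((p-1)\gamma a,\;1,\;\tfrac{p-1}2\gamma a,\;\tfrac{p-1}2\gamma a\Big)+o(1).$$
This matrix has a bounded inverse and $\langle Lz,\xi_l\rangle=o(\delta)$. Hence $x_i\to0$.

We now know that $\|\sqrt v\,(z-z'')\|\to0$. Moreover $\|z_\phi\|^2\geq1+(m_0^2-1)\|z''\|^2$. Therefore
\begin{align*}
\delta^{-1}\langle\partial_aLz,z\rangle&=-(\gamma+o(1))\|z_\phi\|^2+\langle vz,z\rangle+o(1)\\
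&\le-\gamma-\big(\gamma(m_0^2-1)-p\|\beta\|_\infty^{p-1}\big)\|z''\|^2+o(1),
\end{align*}
and \eqref{goal} follows from Lemma \ref{airy}(ii).
\end{proof}

\begin{lemma}\label{adm}
If $q_i\to\infty$ fast enough, there are $x_i\in[q_i,2q_i]$ such that every sequence of integers $j_i$ with $j_i^{1/3}-x_i\to0$ is admissible.
\end{lemma}
\begin{proof}
Enumerate the $d_{mn}$ as $d_1,d_2,\dots$ The set $\{x:\dist(d_lx,\mathbb Z)<2^{-l-2}\}$ is periodic with density $2^{-l-1}$. These densities have sum $1/2$. So if $q_i$ is large enough, the sets with $l\le i$ do not cover $[q_i,2q_i]$, and we take $x_i$ outside them.
\end{proof}

\section{Some remarks}

\noindent
For $a=0$, Proposition \ref{wkb} is the classical construction of whispering gallery quasimodes \cite{BaBu,La}. A quasimode need not be close to an eigenfunction. The solutions obtained here, on the other hand, are within $O(j^{-30p})$ of $u_0$, so they do concentrate along $\Gamma$. The reason is that the nonlinearity shifts the frequency of the wave relative to the rest of the spectrum. Whispering gallery solutions of stationary semilinear eigenvalue problems are studied in \cite{Lin}.

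Two further ideas are borrowed. Combining an approximation of very high order with the monotone motion of small eigenvalues is the strategy of Malchiodi and Montenegro \cite{MaMo} for elliptic problems, where only finitely many modes resonate for each value of the parameter. Proving decay by means of sparse barriers is familiar in spectral theory, see Simon and Spencer \cite{SS}. Step 3 of Lemma \ref{inv} produces such barriers, and it takes the place of the separation of singular sites in \cite{CW,Bo,BB}.

Both theorems hold also for $u_{tt}-\Delta u-u^p=0$. In this case $\gamma$ and $v$ change sign in \eqref{freq} and in the formulas for $L$ and $\partial_aL$. The $4\times4$ matrix remains invertible, and Theorem \ref{stab} is applied with the parameter $-a$.

We do not know whether the null sets of energies and periods can be removed, nor whether (A2) is needed.

\section{Applications}

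\noindent
We now apply Theorem \ref{stab} to the two scalings of Section 2. By \eqref{shape} and the bound on $w$, the first harmonic of $u_0+w$ is not zero. So the corresponding solution of \eqref{eq} has minimal period $2\pi/\Omega_j(a)$, which tends to zero as $j\to\infty$.

\subsection{Prescribed energy}

\noindent
In finite dimension, the existence of a periodic orbit on a convex or starshaped level is due to Weinstein \cite{We} and Rabinowitz \cite{R1}. Here the energy is not small, but it is carried by a wave of small amplitude and high frequency.

\begin{proof}[Proof of Theorem \ref{thmE}]
Let $r=2p+2$, so that $\delta^{2/(p-1)}=\varepsilon^4$. Fix $I$ and an increasing admissible sequence, which exists by Lemma \ref{adm}. For large $j$ in it, Proposition \ref{trans} and Theorem \ref{stab} give solutions $u=u_0+w$ for $a\in G_j$, where $|I\setminus G_j|\le Cj^{-3p}$. The energy of $u$ equals its time average
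$$\mathcal E(\Omega,u)=\frac{\Omega^2}2\langle u_\phi,u_\phi\rangle-\frac12\langle\Delta u,u\rangle+\frac{\langle u^p,u\rangle}{p+1}.$$
By \eqref{shape} and \eqref{freq}, we have $\Omega^2\langle\partial_\phi u_0,\partial_\phi u_0\rangle=\pi a^{2/(p-1)}+O(\varepsilon)$ and $\langle u_0^p,u_0\rangle=O(\varepsilon)$. Pairing $F(\Omega,u_0)$ with $u_0$ shows that $-\langle\Delta u_0,u_0\rangle=\pi a^{2/(p-1)}+O(\varepsilon)$ too. Hence
$$\mathcal E(\Omega,u_0)=\pi a^{2/(p-1)}+O(\varepsilon)\qquad\text{on }\mathcal O .$$
By the bounds on $w$, the difference $\mathcal E(\Omega,u)-\mathcal E(\Omega,u_0)$ has supremum and Lipschitz constant $o(1)$ on $G_j$. So $a\mapsto\mathcal E(\Omega,u)$ extends to a function $\mathcal E_j$ on $I$, in such a way that the $\mathcal E_j$ are uniformly Lipschitz and converge uniformly to $\pi a^{2/(p-1)}$.

Every $E$ in the interior of the range of this limit belongs to $\mathcal E_j(I)$ for large $j$. The sets $\mathcal E_j(I\setminus G_j)$ have summable measures. By the Borel-Cantelli lemma, almost every such $E$ belongs to $\mathcal E_j(G_j)$ for all large $j$ in the sequence. We conclude by exhausting $(0,\infty)$ with countably many intervals $I$.
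\end{proof}

\subsection{Prescribed period}

\noindent
For the string with a commensurable period we refer to \cite{R2,BCN,MM}. In a disc or a ball one can use the symmetry, looking for radial solutions \cite{WJ} or for rotating waves \cite{KW}. Small forced solutions in the disc are obtained in \cite{Di}. In our setting we have to make $\Omega_j(a)$ a multiple of $\omega=2\pi/T$.

\begin{proof}[Proof of Theorem \ref{thmT}]
Let $r=2$. For each integer $b\geq2$, take $I_b=[1,b]$ and fix a neighbourhood $\mathcal O$ of it. For every $j$ such that Theorem \ref{stab} applies on $I_b$ with the data of Proposition \ref{trans}, let $G_{j,b}$ be the resulting set and put $Z_{j,b}=\Omega_j(I_b\setminus G_{j,b})$. Then $|Z_{j,b}|\le C_bj^{-3p}$, and $Z_{j,b}\subset[0,2j]$ for large $j$. Given $\omega_0>0$, the set of $\omega\geq\omega_0$ having a multiple in $Z_{j,b}$ has measure $O(j^{1-3p})$. Hence almost every $\omega>0$ is irrational and has, for each $b$, a multiple in only finitely many $Z_{j,b}$. Fix such an $\omega$.

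Let $q_i$ be a rapidly increasing sequence of denominators of convergents of $1/\omega$, and let $x_i$ be given by Lemma \ref{adm}. We omit the index $i$. Modulo $1$, each multiple of $1/q$ is within $1/q$ of some $l/\omega$ with $0\le l<q$. So every closed interval of length $3\omega/q$ contains a number $k\omega-l$ with $k\in\mathbb Z$ and $0\le l<q$.

For $j=\lfloor x^3\rfloor+l$ with $0\le l<q$ we have $j^{1/3}=x+O(1/x)$. Put $A=\lfloor x^3\rfloor+c_{n_0}x$. By \eqref{freq} there is $C_0$, independent of $b$, such that for each $b$ and all large $i$
$$\Big|\Omega_j(a)-A-l-\frac{\gamma a}{2x}\Big|\le\frac{C_0}x,\qquad a\in I_b .$$
Choose $b$ with $\gamma(b-1)/2-2C_0\geq6\omega$. Then the interval
$$\Big[A+\frac{\gamma/2+C_0}x,\;A+\frac{\gamma b/2-C_0}x\Big]$$
has length at least $3\omega/q$, so it contains some $k\omega-l$. For the corresponding $j$ there is $a\in I_b$ with $\Omega_j(a)=k\omega$.

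The integers $j=j_i$ obtained in this way form an admissible sequence. So for large $i$ Theorem \ref{stab} applies, and $k\omega\notin Z_{j,b}$ by the choice of $\omega$. Thus $a\in G_{j,b}$, and $(u_0+w)(k\omega t,x)$ is a smooth $T$-periodic solution of \eqref{eq}. By \eqref{shape}, its maximum is at least $c\,\delta^{1/(p-1)}=c\,j^{2/(3p-3)}$, which tends to infinity.
\end{proof}

\end{document}
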